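\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Inv}{Invariant}
\newcommand{\MSF}{\mathrm{MSF}}
\newcommand{\Tour}{\mathrm{Tour}}

\title{Fully-Dynamic Minimum Spanning Forest without Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of Wulff-Nilsen's theorem that a minimum spanning forest of an $n$-vertex graph can be maintained under edge insertions and deletions in $O(n^{1/2-c})$ worst-case time per update, for a constant $c>0$. The proof yields more than that theorem asks for: the data structure is deterministic and its worst-case update time is $2^{O(\log^{3/4}n)}$. All earlier proofs known to us rely on expander decomposition and expander pruning. Ours needs only textbook tools such as Kruskal's algorithm and balanced search trees. Its main step assigns to each non-tree edge a closed walk that certifies that the edge is not in the forest, in such a way that no edge is used by many walks. The walks are found by matching the positions of their two ends on an Euler tour, one digit at a time.
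\end{abstract}

\section{Introduction}\label{sec:Intro}
In the fully-dynamic minimum spanning forest (MSF) problem, a simple graph on $n$ vertices starts with no edges and is changed by inserting or deleting one weighted edge at a time. After every change, a data structure has to report which edges entered and left the MSF. We are interested in the time needed for a single update in the worst case.

Frederickson~\cite{Frederickson} obtained $O(\sqrt m)$ for graphs with $m$ edges, and Eppstein et al.~\cite{Sparsification} lowered this to $O(\sqrt n)$. Holm et al.~\cite{HLT} reached polylogarithmic amortized time, but the worst-case bound stood until Wulff-Nilsen~\cite{WN} gave a Las Vegas structure with update time $O(n^{1/2-c})$ for a small constant $c>0$. Nanongkai and Saranurak~\cite{NS} independently obtained a bound of this form for unweighted spanning forests.

Nanongkai, Saranurak, and Wulff-Nilsen~\cite{NSW} then improved the MSF bound to $n^{o(1)}$, and Chuzhoy et al.~\cite{CGLNPS} made their structure deterministic. Recently, Meierhans, Probst Gutenberg, and Yeh~\cite{MPY}, building on a connectivity structure of the first two authors~\cite{MP}, achieved polylogarithmic worst-case time with high probability. Every one of these structures that beats $\sqrt n$ decomposes a graph into expanders and prunes the expanders as edges are deleted. Both tasks take substantial work, and a further hierarchy is built on top of them to deal with the weights.

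\subsection{Our results}
We prove the following theorem from first principles.

\begin{theorem}\label{Thm:Main}
There is a deterministic data structure for fully-dynamic MSF on $n$ vertices whose initialization time and worst-case update time are $2^{O(\log^{3/4}n)}$.
\end{theorem}

The main theorem of~\cite{WN} asks for a Las Vegas structure with update time $O(n^{1/2-c})$, both in expectation and with probability $1-n^{-d}$ for any constant $d$. Theorem~\ref{Thm:Main} gives this for every $c<1/2$, with probability $1$.

The contribution is the proof. A deterministic $n^{o(1)}$ bound is known~\cite{CGLNPS}, and the randomized structure of~\cite{MPY} is faster than ours. However, we use no expanders, flows, random walks, or sampling. We also need no dynamic trees, no degree reduction, and no reduction to the decremental problem, and we do not call the structures of~\cite{Frederickson,Sparsification}.

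\subsection{High-level description and overview of paper}
Section~\ref{sec:Prelim} fixes notation and a parameter $\gamma=2^{O(\sqrt{\log n})}$. The proof then has three parts.

\paragraph{Restricted MSF structure (Section~\ref{sec:Restricted})}
We first handle a bounded number of updates to a given graph with MSF $F$. Each edge $e\notin F$ receives a \emph{witness}: a closed walk made of $e$, edges of $F$, and edges lighter than $e$. While its witness is intact, $e$ cannot enter the MSF and is ignored. No edge lies on more than $\gamma$ witnesses, so after $\Delta$ updates only $O(\gamma\Delta)$ edges outside $F$ matter. Compressing the paths of $F$ between them leaves a graph with $O(\gamma\Delta)$ edges, whose MSF we maintain recursively.

The closest earlier idea is due to Meierhans and Probst Gutenberg~\cite{MP}. In their deterministic reduction for connectivity, they ignore an edge until the path that represents it in a low-congestion embedding is hit. They obtain the embeddings from expander techniques. Our witnesses play the same role and also respect the order of the weights. Path compression comes from Henzinger and King~\cite{HK} and Holm et al.~\cite{HLT}, and recursing on the compressed graph comes from~\cite{NSW}.

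\paragraph{Reduction to the restricted problem (Section~\ref{sec:Reduction})}
The bound on the number of updates is removed by preparing a fresh structure in the background. This is standard global rebuilding~\cite{Overmars}, which is also used in~\cite{WN}.

\paragraph{Finding witnesses (Section~\ref{sec:Witnesses})}
This part replaces the expanders. We number the positions on an Euler tour of $F$ with $k$-digit numbers. The walk of $e$ is at first just $e$. In round $j$, we extend it by a piece of the tour and by the walk of a lighter edge, so that its two ends agree in the first $j$ digits. A round roughly triples the congestion, and after $k$ rounds all walks are closed.

We have not seen this construction before, but it borrows two ideas. Cancelling digits block by block is the pattern of the algorithm of Blum, Kalai, and Wasserman~\cite{BKW}, and the lighter edge is chosen as the parent in McCreight's priority search tree~\cite{McCreight}. Related objects without the weight condition include cycle bases of low congestion~\cite{FH,Knauer,LPS}, short cycle decompositions~\cite{CGPSSW,LSY}, and cycle covers of low congestion~\cite{PY}. We use no result from these papers.

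\section{Preliminaries}\label{sec:Prelim}
We work on a Word-RAM with $\Theta(\log n)$-bit words, where $n\ge2$. Weights are only copied and compared, and ties in the input are broken by the names of the endpoints. From now on, a \emph{graph} is a loopless multigraph on the vertex set $\{1,\ldots,n\}$ with distinct edge weights. We identify a graph with its edge set and store nothing for isolated vertices. Vertices and edges are looked up by name or by weight in balanced search trees. An edge that is deleted and inserted again counts as a new edge.

We use the following textbook facts about the unique minimum spanning forest $\MSF(G)$.
\begin{description}
\item[Cycle rule:] An edge of $G$ is outside $\MSF(G)$ iff it is the heaviest edge of some cycle.
\item[Cut rule:] If $e\in\MSF(G)$ and $X$ is the vertex set of one of the two trees created by removing $e$ from $\MSF(G)$, then $e$ is the lightest edge of $G$ leaving $X$.
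\item[Subgraph rule:] If $H\subseteq G$ then $\MSF(G)\cap H\subseteq\MSF(H)$. If moreover $\MSF(G)\subseteq H$, then $\MSF(H)=\MSF(G)$.
\end{description}
Also, one update adds at most one edge to the MSF and removes at most one.

Writing $\lg$ for $\log_2$, we fix the parameters
\[
 s=\max\{4,\lceil(2\lg n)^{1/4}\rceil\},\qquad k=s^2,\qquad N=2^{k^2},\qquad \gamma=4k^26^k,\qquad \beta=9(\gamma+1).
\]
Note that $n^2\le N=n^{O(1)}$ and $\log^2n=O(\gamma)$. All our graphs have at most $N$ edges, and all constants hidden in $O(\cdot)$ are absolute.

An \emph{$(m,T)$-structure} is a deterministic fully-dynamic MSF structure for graphs that start empty and never have more than $m$ edges, such that its initialization and each update take time at most $T$.

\section{Restricted MSF Structure}\label{sec:Restricted}
In this section, we give a structure that starts from an arbitrary graph and supports a limited number of updates. This is enough by the next theorem, which is proved in Section~\ref{sec:Reduction}.

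\begin{theorem}\label{Thm:Reduction}
Let $m\le N$ and $\Delta$ be positive integers. Suppose that a deterministic structure can be built for any graph with at most $m$ edges in time $P$, and for the empty graph in time $U$, and that it then maintains the MSF under $4\Delta$ updates in time $U$ each. Then there is an $(m,O(U+P/\Delta+\log n))$-structure.
\end{theorem}

We assume that an $(m',T)$-structure is available for some $m'$ with $4\beta\le m'\le N$, and we set
\[
 \Delta=\lfloor m'/(4\beta)\rfloor\ge m'/(8\beta).
\]
Let $G_0$ be the initial graph, $m$ its number of edges, and $G$ the current graph.

\subsection{Preprocessing}
We compute $F=\MSF(G_0)$ with Kruskal's algorithm. The forest $F$ stays fixed, even when some of its edges are deleted from $G$. We then apply the following theorem, which is proved in Section~\ref{sec:Witnesses}.

\begin{theorem}\label{Thm:Witnesses}
Given a graph $G_0$ with $m\le N$ edges and $F=\MSF(G_0)$, a deterministic $O(\gamma m)$ time algorithm finds a closed walk $W(e)$ in $G_0$ for each $e\in G_0-F$ such that
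\begin{enumerate}
\item $W(e)$ traverses $e$ exactly once, and each of its other edges is in $F$ or is lighter than $e$, and
\item all the walks together traverse each edge of $G_0$ at most $\gamma$ times.
\end{enumerate}
\end{theorem}

With each $f\in G_0$ we store the list $L(f)$ of the at most $\gamma$ edges $e$ whose witness $W(e)$ contains $f$. Edges inserted later have empty lists. Each edge of $G-F$ is either \emph{dormant} or \emph{active}, and initially all of them are dormant.

\paragraph{The compressed graph:}
We root each tree of $F$, counting isolated vertices as trees. Some vertices are \emph{terminals}; initially these are the roots. Let $F^*$ be the union of the paths in $F$ from the terminals to their roots. A \emph{segment} is the path in $F$ from a non-root terminal up to its nearest proper ancestor that is a terminal. We maintain the following.

\begin{Inv}\label{Inv:Terminals}
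Every non-terminal vertex of $F^*$ has exactly one child in $F^*$. The endpoints of all active edges and of all deleted edges of $F$ are terminals.
\end{Inv}

Thus the segments partition the edges of $F^*$ and meet only in terminals. Each deleted edge of $F$ is a segment by itself, and we call all other segments \emph{intact}.

The \emph{compressed graph} $K$ consists of the active edges and one edge for each intact segment. That edge joins the ends of the segment and has the largest weight found on the segment. Different edges of $K$ get their weights from different edges of $G$, so the weights in $K$ are distinct. Initially $K$ is empty, and we maintain $\MSF(K)$ with an $(m',T)$-structure.

\subsection{Updates}
We use two subroutines.
\begin{description}
\item[\texttt{Mark}$(v)$:] Let $u$ be the lowest ancestor of $v$ in $F^*$, possibly $v$ itself. If $u$ is not a terminal, make it one. This splits the segment through $u$, so delete the edge of that segment from $K$ and insert the edges of its two parts. Then, if $v\ne u$, make $v$ a terminal and insert into $K$ the edge of the new segment from $v$ to $u$.
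\item[\texttt{Activate}$(e)$:] Apply \texttt{Mark} to both endpoints of $e$, make $e$ active, and insert it into $K$.
\end{description}
The only old vertex of $F^*$ that can gain a child in \texttt{Mark}$(v)$ is the terminal $u$, and each new non-terminal vertex of $F^*$ has one child. So both subroutines preserve Invariant~\ref{Inv:Terminals}. They make at most $4$ and $9$ updates to $K$, respectively.

\paragraph{Inserting an edge $e$:} We add $e$ to $G$ and call \texttt{Activate}$(e)$.

\paragraph{Deleting an edge $f$:} We first activate every dormant edge in $L(f)$. If $f$ was dormant then $f\in L(f)$, so $f$ is now either active or in $F$. Next we apply \texttt{Mark} to both endpoints of $f$. In either case $f$ is now an edge of $K$, and we delete it from $K$ and from $G$. This preserves Invariant~\ref{Inv:Terminals}.

\medskip
An update to $G$ causes at most $9\gamma+9=\beta$ updates to $K$. Hence, during the first $4\Delta$ updates, $K$ never has more than $4\Delta\beta\le m'$ edges, as its structure requires.

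\subsection{Correctness}
The next two lemmas show that after every update, $\MSF(G)$ can be read off from $\MSF(K)$.

\begin{Lem}\label{Lem:Dormant}
No dormant edge belongs to $\MSF(G)$.
\end{Lem}
\begin{proof}
Let $e$ be dormant and let $H=G_0\cap G$. Deleting any edge of $W(e)$ would have activated $e$, so $W(e)$ lies in $H$. Suppose that $e\in\MSF(G)$. Then $e\in\MSF(H)$ by the subgraph rule. Let $X$ be the vertex set of one of the two trees created by removing $e$ from $\MSF(H)$. Since $W(e)$ is closed and traverses $e$ exactly once, it contains another edge $g$ leaving $X$, and $g\notin\MSF(H)$. The subgraph rule gives $F\cap H\subseteq\MSF(H)$, so $g\notin F$. By Theorem~\ref{Thm:Witnesses}, $g$ is then lighter than $e$, contradicting the cut rule in $H$.
\end{proof}

\begin{Lem}\label{Lem:Compressed}
An edge of $G$ is outside $\MSF(G)$ iff it is dormant or has the same weight as an edge of $K-\MSF(K)$.
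\end{Lem}
\begin{proof}
Let $G'$ be $G$ without its dormant edges. By Lemma~\ref{Lem:Dormant} and the subgraph rule, $\MSF(G')=\MSF(G)$. The subtree below an edge of $F-F^*$ contains no terminal and hence touches no active edge, so such an edge is on no cycle of $G'$. The remaining edges of $G'$ are the active edges and the edges of intact segments. By Invariant~\ref{Inv:Terminals}, they form a subdivision of $K$. So the cycles of $G'$ correspond to the cycles of $K$, and corresponding cycles have the same largest weight. The lemma follows from the cycle rule applied to $G'$ and to $K$.
\end{proof}

\subsection{Implementation and performance}
During preprocessing, we number the non-isolated vertices of $F$ in preorder. Each of them stores its depth and the interval of numbers in its subtree. For every $i$, it also stores a jump pointer to its $2^i$th ancestor, if there is one, and the largest weight on the path to that ancestor. This takes $O(m\log n)$ time and gives the largest weight on any segment in $O(\log n)$ time. The numbered terminals are kept in a search tree in preorder, and each segment is stored at its lower end. Isolated vertices of $F$ are terminals from the start, so \texttt{Mark} does nothing for them.

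Consider \texttt{Mark}$(v)$ for any other vertex $v$. A vertex is in $F^*$ iff its interval contains a terminal, which takes one search to test. Since $F^*$ is closed under taking ancestors, binary search with the jump pointers finds $u$ in $O(\log^2n)$ time. If $u$ is not a terminal, every terminal below $u$ lies in the subtree of the lower end of the segment through $u$. That lower end is therefore the first terminal after $u$ in preorder. So \texttt{Mark} takes $O(\log^2n)=O(\gamma)$ time apart from its updates to $K$.

To report changes, we keep a bit with each edge of $G$ and of $K$ telling whether it is in the MSF of that graph. The bits for $K$ are set from the reports of its structure. By Lemma~\ref{Lem:Compressed}, the bit of an edge of $G$ can change only if an edge of $K$ with the same weight was inserted, deleted, or reported during the update. There are $O(\beta)$ such weights, and we check each of them in $O(\log n)$ time at the end of the update. We have shown the following.

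\begin{Lem}\label{Lem:Performance}
The structure of this section is built in $O(\gamma m+T)$ time and maintains $\MSF(G)$ under $4\Delta$ updates in $O(\gamma T+\gamma^2)$ worst-case time each.
\end{Lem}

\paragraph{Proving Theorem~\ref{Thm:Main}:}
Let $r=2^{s^3}$, so that $r^s=N$. Since $s\ge4$ and $k\ge16$, we have $4\beta\le288k^26^k\le16^k\le r$. We claim that for a large enough constant $C$ and for $i=1,\ldots,s$, there is an $(r^i,T_i)$-structure with $T_i=(C\gamma)^ir$.

For $i=1$, we run Kruskal's algorithm after every update and compare the result with the previous forest. This takes $O(r\log n)=O(\gamma r)$ time.

Given the claim for some $i<s$, we apply Lemma~\ref{Lem:Performance} with $m'=r^i$ and then Theorem~\ref{Thm:Reduction} with $m=r^{i+1}$. Since $\Delta\ge r^i/(8\beta)$ and $T_i\ge\gamma r$, the resulting time bound is
\[
 O\!\left(\gamma T_i+\gamma^2+\frac{\gamma r^{i+1}+T_i}{\Delta}\right)=O(\gamma T_i+\gamma^2r)=O(\gamma T_i).
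\]
The hidden constant does not depend on $C$ or $i$, so the claim follows.

A simple graph has fewer than $n^2\le r^s$ edges, so the structure for $i=s$ solves the whole problem. As $\gamma=2^{O(s^2)}$, its time bound is $(C\gamma)^sr=2^{O(s^3)}=2^{O(\log^{3/4}n)}$. \qed

\section{Reduction to the Restricted Problem}\label{sec:Reduction}
In this section, we prove Theorem~\ref{Thm:Reduction}. Divide the updates into epochs of length $2\Delta$. At the start of each epoch, we have a copy $B$ of the current edge set, kept in a search tree, and an up-to-date instance of the given structure that has received at most $2\Delta$ updates. For the first epoch, this instance is built on the empty graph in time $U$. The instance handles all updates of the epoch and reports the changes to the MSF, so it receives at most $4\Delta$ updates in total.

Meanwhile, we prepare its successor. Every update of the epoch is appended to a queue when it arrives. During the first $\Delta$ updates, we leave $B$ unchanged and build a new instance from it, performing $\lceil P/\Delta\rceil$ steps of this work per update. During each of the last $\Delta$ updates, we remove the two oldest updates from the queue and apply them to $B$ and to the new instance. At the end of the epoch the queue is empty, both $B$ and the new instance are up to date, and the latter has received $2\Delta$ updates. It now takes over, and the memory of the old instance is overwritten by the next one to be built.

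An update costs at most three updates to instances, two updates to $B$, and $\lceil P/\Delta\rceil$ steps of building. This is $O(U+P/\Delta+\log n)$ time. \qed

\section{Finding Witnesses}\label{sec:Witnesses}
In this section, we prove Theorem~\ref{Thm:Witnesses}. We first need a way to give each edge a lighter partner without using any partner, or any stretch of the tour, too often.

\begin{Lem}\label{Lem:Parents}
Let $S$ be a set of $q\ge1$ edges, each labeled with an integer $x(e)$. In $O(q\log(2q))$ time, we can give every $e\in S$ except the lightest a \emph{parent} $p(e)\in S$ that is lighter than $e$, such that
\begin{enumerate}
\item each edge is the parent of at most two edges, and
\item for each integer $i$, the interval $[i,i+1]$ lies between $x(e)$ and $x(p(e))$ for at most $2\lg q$ edges $e$.
\end{enumerate}
\end{Lem}
\begin{proof}
Sort $S$ by label once. If $q=1$ there is nothing to do. Otherwise, remove the lightest edge $g$ and cut the rest of the list into a prefix and a suffix, each of size at most $q/2$. Recurse on each non-empty part and make $g$ the parent of the lightest edge of that part. The time bound and the first property are immediate. As the list is sorted, $[i,i+1]$ lies between two labels of the same part for at most one of the two parts. By induction, the count in the second property is at most $2+2\lg(q/2)=2\lg q$.
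\end{proof}

\subsection{The algorithm}
We treat each non-trivial component of $G_0$ separately, so assume that $F$ is a tree. Let $v_0,v_1,\ldots,v_\ell$ be an Euler tour of $F$, that is, a closed walk traversing each edge of $F$ exactly twice. We call $0,\ldots,\ell$ \emph{positions}. For positions $x$ and $y$, let $\Tour[x,y]$ be the part of the tour from position $x$ to position $y$, traversed backwards if $y<x$.

Let $b=2^k$. Since $\ell<2n\le N=b^k$, every position can be written with exactly $k$ digits in base $b$. A \emph{$j$-block} is a maximal set of positions that agree in their $j$ most significant digits. Blocks are intervals, there is only one $0$-block, each $(j-1)$-block consists of at most $b$ $j$-blocks, and each $k$-block is a single position.

For each $e\in G_0-F$, we keep two positions $x(e)$ and $y(e)$ and a walk $W(e)$ from $v_{x(e)}$ to $v_{y(e)}$. Initially, $W(e)$ is the single edge $e$, and $x(e)$ and $y(e)$ are the first positions at which the tour visits its two endpoints. The position $y(e)$ never changes.

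We perform rounds $j=1,\ldots,k$. In round $j$, we group the edges $e\in G_0-F$ by the $j$-block containing $y(e)$, and we apply Lemma~\ref{Lem:Parents} to each group with the labels $x(e)$. Then we update all edges simultaneously, using the old values on the right-hand sides:
\begin{align*}
 W(e)&\leftarrow \overline{W(p)}\cdot\Tour[x(p),x(e)]\cdot W(e), & x(e)&\leftarrow y(p) &&\text{if $e$ has parent $p$,}\\
 W(e)&\leftarrow \Tour[y(e),x(e)]\cdot W(e), & x(e)&\leftarrow y(e) &&\text{if $e$ is lightest in its group.}
\end{align*}
Here the dot denotes concatenation and the bar denotes reversal. In both cases the new walk starts at the new $v_{x(e)}$ and still ends at $v_{y(e)}$.

\subsection{Correctness and performance}
Let $\lambda_j$ be the largest number of times that any one edge is traversed by all the walks together after round $j$, where round $0$ is the initialization.

\begin{Lem}\label{Lem:Rounds}
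For $j=0,\ldots,k$, the following hold after round $j$:
\begin{enumerate}
\item for each $e\in G_0-F$, the positions $x(e)$ and $y(e)$ are in the same $j$-block,
\item each $W(e)$ traverses $e$ exactly once, and each of its other edges is in $F$ or is lighter than $e$, and
\item $\lambda_j\le 4k^2b\cdot3^j$.
\end{enumerate}
\end{Lem}
\begin{proof}
We use induction on $j$. The case $j=0$ is clear, with $\lambda_0\le1$. Let $j\ge1$. The first part holds because $e$ and its parent are in the same group. For the second part, everything added to $W(e)$ comes from the tour or from the old walk of the parent $p$. Each edge of that walk is in $F$ or is no heavier than $p$, and $p$ is lighter than $e$.

For the third part, each old walk occurs at most three times in the new walks: once for its own edge and once for each of at most two children. It remains to count the new pieces of the tour. Consider the group of a $j$-block, and let $J$ be the $(j-1)$-block containing that block. By the first part for round $j-1$, all old positions $x(e)$ and $y(e)$ of the group are in $J$, so all pieces added for the group stay inside $J$. A given step of the tour, from position $i$ to position $i+1$, is therefore used by at most $b$ groups. By Lemma~\ref{Lem:Parents}, each group uses it at most $2\lg N+1=2k^2+1$ times, where the last $1$ accounts for the lightest edge. Each edge of $F$ corresponds to two steps. With $\mu=b(2k^2+1)$, we get
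\[
 \lambda_j\le3\lambda_{j-1}+2\mu,\qquad\text{that is,}\qquad \lambda_j+\mu\le3(\lambda_{j-1}+\mu).
\]
The same inequality holds for the earlier rounds, so $\lambda_j\le3^j(1+\mu)\le4k^2b\cdot3^j$.
\end{proof}

\paragraph{Proving Theorem~\ref{Thm:Witnesses}:}
Apply Lemma~\ref{Lem:Rounds} with $j=k$. The first part gives $x(e)=y(e)$, so every walk is closed. The other two parts are the two conditions of the theorem, because $4k^2b\cdot3^k=\gamma$. Round $j$ takes $O(m\log n)=O(k^2m)$ time to form the groups and choose the parents, and $O(\lambda_jm)$ time to write out the new walks. Both are $O(3^{j-k}\gamma m)$, so all rounds together take $O(\gamma m)$ time. \qed

\section{Concluding Remarks}\label{sec:Conclusion}
We have shown that subpolynomial worst-case update time for fully-dynamic MSF follows from one elementary static construction together with path compression and global rebuilding.

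Two losses separate this argument from a polylogarithmic bound. The congestion of the witnesses grows by a constant factor in each round, and the number of updates grows by a factor of $O(\gamma)$ at each level of the recursion. The hierarchies of~\cite{MP,MPY} are designed to avoid a loss of the second kind. We leave open whether the first can be avoided: can witnesses with polylogarithmic congestion be found deterministically in near-linear time?

\end{document}
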